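# Global existence versus blow-up for the good Boussinesq equation: a complete criterion in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which finite-energy solutions of the good Boussinesq equation on the line are global. A solution exists for all $t\in\mathbb R$ if and only if the Lax operator of its initial datum, shifted by some real constant, is disconjugate. It exists for all $t\ge0$ if and only if finitely many Darboux transformations take the datum to one of this kind. No smallness, symmetry, extra decay or spectral genericity is assumed. It follows that global solutions are bounded and that finite-time blow-up is stable. For zero initial velocity, the solution is global exactly when $-8\partial_x^2+\frac12-u_0\ge0$.

## 1. Introduction

We write the good Boussinesq equation $u_{tt}-u_{xx}+u_{xxxx}+(u^2)_{xx}=0$ as
$$u_t=v_x,\qquad v_t=(u-u_{xx}-u^2)_x. \tag{1}$$
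Its energy space is $X=H^1(\mathbb R)\times L^2(\mathbb R)$, with all functions real. The conserved energy of $z=(u,v)$ is
$$E(z)=\int \tfrac12(v^2+u_x^2+u^2)-\tfrac13u^3\,dx .$$
Each $z_0\in X$ has a unique maximal solution on an interval $(T_-,T_+)$. At a finite endpoint, $\|z(t)\|_X\to\infty$.

### Previous results

The local theory is well developed. Kishimoto [15] proved sharp local well-posedness in $H^{-1/2}$. On the half-line there are local results of Compaan and Tzirakis [9] and, for Robin conditions, of Agarwal and Mantzavinos [1]. We address the question these results lead to: which local solutions continue forever? The known answers are partial.

* **Small data** give global solutions. This is due to Linares [19] in $X$. Harrop-Griffiths [12] and Chen and Shan [8] recently proved it for data small in $H^{-1/2}\times H^{-3/2}$.
* **Data near a stable soliton** give global solutions, by Bona and Sachs [4]. See [2] for asymptotic stability.
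* **Blow-up** occurs under sufficient conditions such as negative energy, by Kalantarov and Ladyzhenskaya [13] and Sachs [22].
* **Below the ground state energy**, the potential-well method gives a dichotomy. See Liu [20] and, for further references, [7].
* **Explicit multisolitons**, regular and collapsing, were studied by Bogdanov and Zakharov [3]. See also [11].

To our knowledge, no necessary and sufficient condition was known for general data.

### Results

For $z=(u,v)\in X$ consider Zakharov's Lax operator [23], normalized as
$$L_z=\partial_x^3+\Big(\frac u2-\frac14\Big)\partial_x+\frac14\Big(u_x-\frac v{\sqrt3}\Big).$$
For $\lambda\in\mathbb R$, a *$\lambda$-eigenfunction* is a real solution $\phi\in H^3_{\rm loc}(\mathbb R)$ of $L_z\phi=\lambda\phi$. No condition at infinity is imposed. The operator $L_z-\lambda$ is *disconjugate* if every nonzero $\lambda$-eigenfunction has at most two zeros, counted with multiplicity. Set
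$$\mathcal G=\{z\in X:\ L_z-\lambda\text{ is disconjugate for some }\lambda\in\mathbb R\}.$$

**Theorem 1.** *The solution with datum $z_0\in X$ exists for all $t\in\mathbb R$ if and only if $z_0\in\mathcal G$. In that case*
$$\|u(t)\|_{H^1}^2+9\|v(t)\|_{L^2}^2\le18E(z_0)\qquad\text{for all }t. \tag{2}$$

If $\phi$ is a positive eigenfunction of $L_z$, define the *Darboux transform*
$$D_\phi z=\Big(u+6(\phi'/\phi)',\ \ v-2\sqrt3\,(u+3\phi''/\phi)'\Big).$$
It always belongs to $X$, by Lemma 8 below.

**Theorem 2.** *The solution with datum $z_0\in X$ has $T_+=\infty$ if and only if a finite sequence of Darboux transforms takes $z_0$ into $\mathcal G$. In that case at most $1+\frac{10}3E(z_0)$ transforms are needed, and $\sup_{t\ge0}\|z(t)\|_X<\infty$.*

Thus every solution either blows up in finite positive time or stays bounded for $t\ge0$. The two theorems describe different sets. For example, the explicit solution $u=6\partial_x^2\log(\cosh\frac x2-e^{-\sqrt3t/4})$, of the type studied in [3], exists exactly for $t>0$.

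For data at rest the criterion is elementary. Let $H_u=-8\partial_x^2+\frac12-u$ on $L^2(\mathbb R)$.

**Corollary 3.** *Let $u_0\in H^1$ and $v_0=0$. If $H_{u_0}\ge0$, the solution is global. Otherwise it blows up in finite time in both time directions. In particular:*

* *every $u_0\le\frac12$ gives a global solution, whatever its norm;*
* *$u_0=A\operatorname{sech}^2(x/w)$, $w>0$, gives a global solution if and only if $A\le\frac12+\frac2w$.*

For $w=2$ the threshold datum is the ground state $\frac32\operatorname{sech}^2(x/2)$. As $w\to\infty$, the energy of the threshold datum tends to infinity.

**Corollary 4.** *(a) The set of data with $T_+<\infty$ is open in $X$.*

*(b) If the solution with datum $z_0$ blows up in some time direction, there is a bounded interval such that every datum in $X$ agreeing with $z_0$ on that interval also blows up in some time direction.*

Taking $u$ even and $v$ odd, the theorems also settle the half-line problem with $u_x(0,t)=v(0,t)=0$. For $v_0=0$ the criterion is nonnegativity of $H_{u_0}$ with the Neumann condition. We do not treat the Robin conditions of [1].

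### Method and sources

The second half of the Lax pair is a heat equation. It cannot create sign changes, so it preserves disconjugacy, and disconjugacy makes the energy coercive.

For the converse, a concavity argument bounds any global solution along a sequence of times. A continuation argument in $\lambda$, uniform along this sequence, produces positive eigenfunctions. One time direction gives them for $L$ and the other for $L^*$. Together they force disconjugacy.

The concavity argument is Levine's [18], used in the spirit of Cazenave [5]. Lemma 6 is classical [10]. The substitutions in Lemma 7 are of Miura type; compare [6]. The quantity $\mathcal K$ of Section 4 is a renormalized logarithmic transmission coefficient, as in [16, 12, 8]. Precedents for criteria of this kind are McKean's theorem on the Camassa–Holm equation [21] and the role of total positivity for KP solitons [17].

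## 2. Preliminaries

The linear part of (1) generates a unitary group on $X$, and the nonlinearity is locally Lipschitz on $X$. We use the standard consequences ([19], [2, Theorem 1.1]): uniqueness in $C(I;X)$, an existence time depending only on the norm, continuous dependence, persistence of $H^\infty$ regularity, and conservation of $E$.

**Lemma 5.** *If $T_+=\infty$, then $\liminf_{t\to\infty}\|u(t)\|_{H^1}^2\le6E$. In particular $E\ge0$ and $\liminf_{t\to\infty}\|z(t)\|_X<\infty$.*

*Proof.* Otherwise, after a time translation, $\|u(t)\|_{H^1}^2\ge6E+2\eta$ for all $t\ge0$ and some $\eta>0$. Choose $g\in H^2$ so that $r=u(0)-g'$ has $\|r\|_{H^1}\le\varepsilon$. Put $f(t)=g+\int_0^tv$ and $I=\|f\|_2^2$.

Then $f_x=u-r$, so $f\in C(H^2)\cap C^1(L^2)$. We have $I'=2\langle f,v\rangle$ and
$$I''=2\|v\|_2^2-2\langle u-r,\,u-u_{xx}-u^2\rangle=5\|v\|_2^2+\|u\|_{H^1}^2-6E+O\big(\varepsilon(1+\|u\|_{H^1}^2)\big).$$
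For small $\varepsilon$ this gives $I''\ge5\|v\|_2^2+\eta$. Hence $I'>0$ eventually, and $II''\ge\frac54(I')^2$. So $I^{-1/4}$ is positive, concave and strictly decreasing on a half-line, which is impossible. The bound on $v$ follows from energy conservation. ∎

**Change of time.** From now on we use
$$\tau=-\sqrt3\,t,\qquad q=-v/\sqrt3 .$$
Then (1) and the Lax operator become
$$u_\tau=q_x,\qquad 3q_\tau=(u-u_{xx}-u^2)_x, \tag{3}$$
$$L=\partial^3+\alpha\partial+\beta,\qquad \alpha=\tfrac u2-\tfrac14,\quad \beta=\tfrac14(u'+q).$$
The condition $T_+=\infty$ says that the solution is *ancient*, that is, defined for all $\tau\le0$.

Put $\mathcal T(u,q)=(u,-q)$ and $\mathcal R(u,q)(x)=(u(-x),-q(-x))$. If $z(\tau)$ is a solution, so are $\mathcal Tz(-\tau)$ and $\mathcal Rz(\tau)$. The formal adjoint satisfies $L_z^*=-L_{\mathcal Tz}$. Reflection in $x$ takes $\lambda$-eigenfunctions of $L_z$ to $(-\lambda)$-eigenfunctions of $L_{\mathcal Rz}$. Lagrange's identity reads
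$$\psi L\phi-\phi L^*\psi=[\phi,\psi]',\qquad[\phi,\psi]=\phi''\psi-\phi'\psi'+\phi\psi''+\alpha\phi\psi. \tag{4}$$

**The free operator.** Let $P(k)=k^3-k/4$ and $\lambda_*=1/(12\sqrt3)$. All roots of $P=\lambda$ are real exactly when $|\lambda|\le\lambda_*$. On that interval the middle root $\nu(\lambda)$ is odd and strictly decreasing.

For $\lambda>-\lambda_*$ let $\kappa(\lambda)$ be the largest real root. It is positive and simple, and the other roots have smaller real part.

**ODE estimates.** For an eigenfunction put $Y=(\phi,\phi',\phi'')$. Then $Y'=(A_\lambda+B)Y$, where $A_\lambda$ is the companion matrix of $P-\lambda$ and $BY=(0,0,-\beta\phi-\frac u2\phi')$. Note that $\|B\|_{L^2}\lesssim\|z\|_X$. If $\|z\|_X,|\lambda|\le M$, then with $C=C(M)$,
$$|Y(x)|\le Ce^{C|x-x'|}|Y(x')|,\qquad |Y(x)|\le C\int_x^{x+1}|\phi|. \tag{5}$$
The first bound is Gronwall's inequality. For the second, the quadratic Taylor polynomial of $\phi$ at $x$ has $L^1(x,x+h)$ norm at least $ch^3|Y(x)|$, while the remainder has norm $O(h^{7/2})|Y(x)|$. Take $h$ small.

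## 3. Disconjugacy makes the energy coercive

**Lemma 6.** *The following are equivalent.*

*(a) $L-\lambda$ is disconjugate.*

*(b) No $\lambda$-eigenfunction changes sign three times.*

*(c) There are $\phi>0$ and $\psi\ge0$, $\psi\not\equiv0$, with $L\phi=\lambda\phi$, $L^*\psi=\lambda\psi$ and $[\phi,\psi]=0$.*

*In (c) one automatically has $\psi>0$. These conditions imply $|\lambda|\le\lambda_*$, and $\mathcal T\mathcal G=\mathcal G$.*

*Proof.* If $\phi_1,\phi_2$ are $\lambda$-eigenfunctions, their Wronskian $\psi=W(\phi_1,\phi_2)$ solves $L^*\psi=\lambda\psi$, and $[f,\psi]=W(\phi_1,\phi_2,f)$. By counting dimensions, for $\phi\not\equiv0$ the adjoint solutions with $[\phi,\psi]=0$ are exactly the Wronskians $W(\phi,\phi_2)$.

In (c), at a zero of $\psi$ we would have $\psi'=0$, and then $\phi\psi''=0$ by (4). This forces $\psi\equiv0$. So $\psi>0$, and (c) is symmetric in $\phi$ and $\psi$.

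(c)⇒(a). Write $\psi=W(\phi,\phi_2)$. For an eigenfunction $f$ put $g=\phi^2(f/\phi)'/\psi$. Then $g'=\phi\,W(\phi,\phi_2,f)/\psi^2$, and this last Wronskian is constant. If $f$ has three zeros, Rolle's theorem gives two zeros of $g$ and one of $g'$. Hence $g'\equiv0$, $g\equiv0$ and $f\equiv0$.

(a)⇒(c). Let $\phi_n$ have a double zero at $-n$ and be positive elsewhere. Let $f_n$ have a simple zero at $-n$. Then $\psi_n=W(f_n,\phi_n)$ does not vanish at any $x>-n$, since otherwise some combination of $f_n,\phi_n$ would have a double zero at $x$ and a zero at $-n$. After normalization, a subsequence gives nonzero limits $\phi,\psi\ge0$ with $[\phi,\psi]=0$.

It remains to show $\phi>0$. For $n>m$ and $c>0$, the function $\phi_m-c\phi_n$ has a zero in $(-n,-m)$, so it has no double zero in $(-m,\infty)$. Thus $\phi_m/\phi_n$ is increasing there, and $\phi/\phi_m$ is nonincreasing. A zero of $\phi$ would therefore make $\phi$ vanish on a half-line.

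(a)⇒(b) is clear. For (b)⇒(a), suppose $f\not\equiv0$ has a double zero $x_1$ and another zero $x_2$. We choose an eigenfunction $g$ so that $f+\varepsilon g$ has at least three sign changes for small $\varepsilon>0$.

* If $x_2$ is simple, take $g(x_1)f''(x_1)<0$.
* If $x_2$ is double and the evaluations at $x_1,x_2$ are independent functionals on eigenfunctions, take $g(x_i)f''(x_i)<0$ for $i=1,2$.
* Otherwise take $g$ with a simple zero at $x_1$. It also vanishes at $x_2$, and does so simply because it is not a multiple of $f$.

If $|\lambda|>\lambda_*$, the free equation has oscillating solutions. Since $B\in L^2$, (b) then fails on a bounded interval far from the origin. Finally, the symmetry of (c) gives $\mathcal T\mathcal G=\mathcal G$. ∎

**Lemma 7.** *If $z\in\mathcal G$, then $H_u\ge0$. If $u\in H^1$ and $H_u\ge0$, then*
$$\int u^3\le\frac43\int(u'^2+u^2). \tag{6}$$
*Consequently $\|u\|_{H^1}^2+9\|v\|_2^2\le18E(z)$ on $\mathcal G$.*

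*Proof.* Take $\phi,\psi$ from Lemma 6(c). Put $a=\phi'/\phi$, $b=\psi'/\psi$ and $s=(a+b)/4$. The equation $[\phi,\psi]=0$ says
$$\tfrac12-u=8(s'+s^2)+\tfrac32(a-b)^2 .$$
So $\langle H_u\chi,\chi\rangle\ge8\int(\chi'-s\chi)^2\ge0$ for $\chi\in C_c^\infty$.

To prove (6), replace $u$ by $(1-\varepsilon)u$ and approximate in $H^1$. We may thus assume $u\in C_c^\infty$ and $H_u\ge c>0$. Let $H_uh=0$, with $h=e^{x/4}$ near $-\infty$. Strict positivity of $H_u$ implies that $h$ has no zero and is not in $L^2$. So $s=h'/h$ tends exponentially to $\frac14$ at both ends.

Put $m=s^2-\frac1{16}$ and $y=s'+m=-u/8$. Then
$$\tfrac43(u'^2+u^2)-u^3=\tfrac{256}3\,(y'^2+y^2+6y^3).$$
Write $\equiv$ for equality modulo derivatives of polynomials in $s,s'$; these integrate to zero. Using $s'^3\equiv-2ss's''$ and $-2sms''\equiv(6s^2-\frac18)s'^2$, we get
$$\begin{aligned}y'^2+y^2+6y^3&\equiv s''^2-8ss's''+(22s^2-\tfrac18)s'^2+(6s^2+\tfrac58)m^2\\&\equiv(s''-4ss'-sm)^2+(5s^2+\tfrac58)m^2\ \ge0 .\end{aligned}$$
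This proves (6), and (6) gives $E\ge\frac12\|v\|_2^2+\frac1{18}\|u\|_{H^1}^2$. ∎

## 4. Positive eigenfunctions

In this section time is fixed. For a positive $\lambda$-eigenfunction $\phi$, the function $a=\phi'/\phi$ satisfies the Riccati equation
$$a''+3aa'+P(a)-\lambda=-\tfrac12ua-\beta. \tag{7}$$

**Lemma 8.** *Let $\phi$ be a positive $\lambda$-eigenfunction.*

*(a) As $x\to\pm\infty$, $a'\to0$ and $a\to k_\pm$, where $k_\pm$ are real roots of $P=\lambda$. In particular $|Y|/\phi$ is bounded.*

*(b) If $\|z\|_X\le M$, $|\lambda|\le M$ and $|Y|\le M\phi$, then $\|a'\|_{H^1}+\|P(a)-\lambda\|_2\le C(M)$.*

We call $k_\pm$ the *exponents* of $\phi$.

*Proof.* Fix $\lambda_0$, $M$ and a small $\eta>0$.

*Claim.* There are $\varepsilon,N$ such that, if $\|z\|_X\le M$ and $|\lambda-\lambda_0|\le\varepsilon$, then $\mathbb R$ is a union of at most $N$ intervals of the following kind. Each has length at most $N$, or else $|a-k|+|a'|\le\eta$ on it for one real root $k$ of $P=\lambda_0$.

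Split $\mathbb R^3$ into spectral subspaces of $A_{\lambda_0}$ according to the real parts of the eigenvalues. Each subspace belongs to a simple real root, a double real root, or a nonreal pair. Cut $\mathbb R$ into $O(1+M^2/\varepsilon^2)$ intervals $J$ with $\|B\|_{L^2(J)}\le\varepsilon$. Inside $J$, the transfer matrix over a distance $|r|\le R$ is $e^{rA_{\lambda_0}}+O_R(\varepsilon)$.

For a gap between consecutive real parts, let $Y_\pm$ be the components of $Y$ above and below the gap. In suitable norms there are $\gamma_+>\gamma_->0$ such that, inside $J$,
$$|Y_+(x+1)|\ge\gamma_+|Y_+(x)|-C\varepsilon|Y(x)|,\qquad|Y_-(x+1)|\le\gamma_-|Y_-(x)|+C\varepsilon|Y(x)|.$$
Let $\rho=|Y_+|/|Y_-|$ and $\gamma=\sqrt{\gamma_+/\gamma_-}>1$. Given $\delta>0$, for small $\varepsilon$ we obtain
$$\rho(x)\ge\delta\ \Longrightarrow\ \rho(x+1)\ge\min(\gamma\rho(x),1/\delta).$$
Along the integers of $J$, therefore, $\rho$ crosses $[\delta,1/\delta)$ at most once, in boundedly many steps. After we remove boundedly many intervals of bounded length, $Y/|Y|$ is within $O(\delta)$ of a single spectral subspace on each remaining interval.

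A nonzero vector in one of these subspaces generates a free solution that is nonnegative on $\mathbb R$ only if it is a positive multiple of $e_k=(1,k,k^2)$, with $k$ a real root. Fix small neighbourhoods of the vectors $e_k/|e_k|$. By compactness there are $R,c>0$ such that every unit vector in one of the subspaces, outside these neighbourhoods, generates a free solution that falls below $-c$ in $[-R,R]$. Take $\delta$ and then $\varepsilon$ small, and discard the $R$-neighbourhoods of the endpoints of each $J$. Since $\phi>0$, the claim follows.

Taking $\lambda_0=\lambda$ and $\eta$ arbitrarily small proves (a).

For (b) it suffices, by compactness, to treat $\lambda$ near a fixed $\lambda_0$. The functions $a,a'$ are bounded, and the right side of (7) is bounded in $L^2$. Consider a compact subinterval $I$ of an interval on which $a$ is near $k$.

* If $k\ne0$, multiply (7) by $a'$. All terms on the left except $3aa'^2$ are derivatives of bounded functions. Hence $\int_Ia'^2\le C+C\|a'\|_{L^2(I)}$.
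* If $k=0$, multiply (7) by $a-\nu(\lambda)$. Since $P'\le-\frac18$ near $0$, we get $\int_Ia'^2+\frac18(a-\nu)^2\le C+C\|a-\nu\|_{L^2(I)}$.

Summing over the intervals gives $\|a'\|_2\le C$. Now multiply (7) by $a''$ and integrate the term $(P(a)-\lambda)a''$ by parts. This gives $\|a''\|_2\le C$, and then (7) bounds $P(a)-\lambda$. ∎

Now let $\lambda>-\lambda_*$ and $\kappa=\kappa(\lambda)$. Call an eigenfunction

* *recessive* if $Y/\phi\to e_\kappa$ as $x\to-\infty$;
* *regular* if it is positive and $k_-=k_+=\kappa$.

A positive eigenfunction with $k_-=\kappa$ is recessive. With $y=a-\kappa$, equation (7) becomes
$$y''+3\kappa y'+P'(\kappa)y=-3yy'-3\kappa y^2-y^3-\tfrac12u(\kappa+y)-\beta. \tag{8}$$

**Lemma 9.** *(a) A recessive eigenfunction exists and is unique up to a scalar. The line it spans depends continuously on $\lambda>-\lambda_*$.*

*(b) If $\|z\|_X\le M$ and $\lambda\ge C(M)$, there is a regular $\lambda$-eigenfunction.*

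*Proof.* The characteristic roots of the left side of (8) are $k-\kappa$, where $k$ runs over the other roots of $P=\lambda$. They have negative real part. So the Green operator that integrates from $-\infty$ maps $L^2+L^\infty$ to $C^1_b$.

For $R$ large, locally uniformly in $\lambda$, the contraction principle gives a unique small solution of (8) in $C_b^1(-\infty,-R]$. It is continuous in $\lambda$ and has norm $O(\|B\|_{L^2(-\infty,-R)})$. This proves (a).

For (b), put $y(x)=\kappa\hat y(\kappa x)$ and divide (8) by $\kappa^3$. The left side becomes $\hat y''+3\hat y'+(3-\frac1{4\kappa^2})\hat y$. The coefficients involving $z$ become $O(M\kappa^{-3/2})$ in $L^2$. So for large $\lambda$ the contraction works on all of $\mathbb R$ and gives a positive eigenfunction. It is regular because $\kappa$ is then the only real root. ∎

Let $\chi_R(x)=\zeta(|x|-R)$, where $\zeta$ is smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For a regular eigenfunction define
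$$\ell=-\frac{\kappa u/2+\beta}{P'(\kappa)},\qquad \mathcal K=\lim_{R\to\infty}\int\chi_R\,(a-\kappa-\ell)\,dx .$$
Since $\kappa$ is a simple root, Lemma 8 gives $y\in L^2\cap L^\infty$. By (8) the limit exists and equals $-P'(\kappa)^{-1}\int(3\kappa y^2+y^3+\frac12uy)$.

The next lemma supplies the uniformity needed for the converse in Theorem 1.

**Lemma 10.** *Given $\lambda_1>-\lambda_*$ and $M$, there is $\varepsilon>0$ with the following property. Suppose $\|z\|_X\le M$, and $L_z$ has a regular $\lambda_1$-eigenfunction with $|Y|\le M\phi$ and $\mathcal K\ge-M$. Then $L_z$ has a regular $\lambda$-eigenfunction whenever $|\lambda-\lambda_1|<\varepsilon$.*

*Proof.* All constants depend only on $\lambda_1$ and $M$. Let $\kappa=\kappa(\lambda_1)$, and let $F$ be the $A_{\lambda_1}$-invariant plane complementary to $e=e_\kappa$. Choose an inner product in which $e$ is a unit vector orthogonal to $F$ and
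$$\langle A_{\lambda_1}Z,Z\rangle\le(\kappa-g)|Z|^2\quad(Z\in F)$$
for some $g>0$. Then $\langle\cdot,e\rangle$ is the left eigenvector $(\kappa^2-\frac14,\kappa,1)/P'(\kappa)$, so $\langle Be,e\rangle=\ell$.

Let $Z$ be the $F$-component of $Y$, and let $\theta=|Z|/|Y|$. Then
$$(\log|Y|)'\le\kappa+\ell-g\theta^2+C|B|\theta\le\kappa+\ell-\tfrac g2\theta^2+C|B|^2 .$$
Integrate against $\chi_R$. Since $|Y|/\phi\to1$ at both ends,
$$\frac g2\int\theta^2\le C\|B\|_2^2-\mathcal K\le C .$$
The vector $Y/\phi-e=(0,\,y,\,y'+a^2-\kappa^2)$ has $F$-component $Z/\phi$. The projection onto $F$ is injective on vectors with first entry zero. Since $|Y|\le C\phi$, it follows that $|y|+|y'|\le C\theta$. Thus $\|y\|_{H^1}\le C$.

We seek a solution $a+h$ of (7) at the parameter $\lambda$. This requires
$$h''+3ah'+(3a'+3a^2+\alpha)h=\lambda-\lambda_1-3hh'-3ah^2-h^3 .$$
The coefficients on the left differ from $3\kappa$ and $P'(\kappa)$ by functions bounded in $L^2$. By Gronwall's inequality, the propagator of the left side over a distance $r\ge0$ is at most $Ce^{-cr+C\sqrt r}\le C'e^{-cr/2}$.

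For $|\lambda-\lambda_1|<\varepsilon$, the contraction principle now gives a solution on $\mathbb R$ with $\|h\|_{C_b^1}\le C|\lambda-\lambda_1|$. The exponents of the resulting positive eigenfunction are roots of $P=\lambda$ close to $\kappa(\lambda_1)$. So both equal $\kappa(\lambda)$. ∎

## 5. The heat flow, and sufficiency in Theorem 1

Let $z\in C(I;X)$ solve (3). For $\sigma\le\tau$ in $I$, let $U(\tau,\sigma)$ be the propagator of
$$\phi_\tau=\phi_{xx}+\tfrac13u\phi \tag{9}$$
on the spaces $\mathcal C_\gamma=\cosh(\gamma x)\,C_0(\mathbb R)$. Let $\Gamma_h$ be the heat kernel.

Since $u\in C(I;L^\infty)$, Trotter's formula expresses $U(\tau,\sigma)$ as a strong limit of products of the maps $f\mapsto\Gamma_h*(e^{hu(\tau_j)/3}f)$. Gaussian convolution does not increase the number of sign changes [14, Ch. 5]. Hence **$U(\tau,\sigma)$ does not increase the number of sign changes**. The same formula gives, for $f\ge0$ and $m=\frac13\sup_{[\sigma,\tau]}\|u\|_\infty$,
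$$e^{-m(\tau-\sigma)}\,\Gamma_{\tau-\sigma}*f\le U(\tau,\sigma)f\le e^{m(\tau-\sigma)}\,\Gamma_{\tau-\sigma}*f. \tag{10}$$

**Lemma 11.** *(a) $U(\tau,\sigma)$ maps the $\lambda$-eigenfunctions of $L(\sigma)$ bijectively onto those of $L(\tau)$, and this map is continuous in $\lambda$. So an eigenfunction at one time extends uniquely to a solution of (9) on $I$ that is an eigenfunction at all times. We call this a joint eigenfunction.*

*(b) If a nonzero joint eigenfunction is nonnegative at time $\tau-\delta$, with $\delta>0$, and if $|\lambda|\le M$ and $\|z\|_X\le M$ on $[\tau-\delta,\tau]$, then $|Y|\le C(M,\delta)\phi$ at time $\tau$. In particular $\phi(\cdot,\tau)>0$.*

*(c) If a joint eigenfunction is positive at time $\sigma$, it is positive with the same exponents for $\tau\ge\sigma$. Moreover $|Y|\le C\phi$, locally uniformly in $\tau\ge\sigma$.*

*Proof.* (a) Suppose first that $z$ is an $H^\infty$ solution. Direct computation gives
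$$[\partial^2+\tfrac u3,L]=\tfrac12q'\partial+\tfrac14q''+\tfrac1{12}(u-u''-u^2)'=L_\tau .$$
So if $\phi$ solves (9), then so does $(L-\lambda)\phi$. For eigenfunction data all derivatives grow at most exponentially, and uniqueness for (9) shows that eigenfunctions remain eigenfunctions.

Eliminating $\phi'''$ gives a linear equation for $Y_\tau$. Its matrix has diagonal entries $\frac u3,\frac u3-\alpha,\frac u3-\alpha$, hence trace $\frac12$. The Wronskian of three eigenfunctions is therefore multiplied by $e^{(\tau-\sigma)/2}$.

For general $z$, approximate by smooth solutions, keeping $Y(0,\sigma)$ fixed. By (5), the initial eigenfunctions converge in $\mathcal C_\gamma$ for large $\gamma$, and hence so do their images. By (5) and the ODE, the images converge in $C^2_{\rm loc}$ to eigenfunctions. The Wronskian identity persists and gives bijectivity. The same argument gives continuity in $\lambda$, and continuity of $Y$ in $(x,\tau)$.

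(b), (c). By (10) and (5), $|Y(x,\tau)|\le C|Y(x,\sigma)|$ for bounded $\tau-\sigma\ge0$. In (b), with $\sigma=\tau-\delta$, we also have
$$\phi(x,\tau)\ge c\int_x^{x+1}\phi(\cdot,\sigma)\ge c'|Y(x,\sigma)|.$$
In (c), $|Y|/\phi$ is bounded at time $\sigma$ by Lemma 8. So (10) bounds $\phi(x,\tau)/\phi(x,\sigma)$ above and below, uniformly in $x$ and locally uniformly in $\tau\ge\sigma$. Both statements follow. ∎

**Proof of sufficiency in Theorem 1.** Let $L(0)-\lambda$ be disconjugate. For $\tau\ge0$, every $\lambda$-eigenfunction of $L(\tau)$ is the image of one of $L(0)$. So it changes sign at most twice, and $z(\tau)\in\mathcal G$ by Lemma 6. Since $\mathcal T\mathcal G=\mathcal G$, the same holds for $\tau\le0$. Lemma 7 gives (2) on the maximal interval, which must therefore be $\mathbb R$. ∎

**Lemma 12.** *For a joint eigenfunction that is regular at all times, $\mathcal K$ is independent of $\tau$.*

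*Proof.* By (9) and (3), in distributions,
$$\partial_\tau(a-\ell)=\partial_x\Big[a'+a^2-\kappa^2+\frac u3+\frac1{P'(\kappa)}\Big(\frac\kappa2q+\frac14q'+\frac1{12}(u-u''-u^2)\Big)\Big].$$
Test against $\chi_R$, and move the derivatives of $u$ and $q$ onto $\chi_R$. The right side is bounded uniformly in $R$ on compact time intervals, by Lemma 11(c). For each $\tau$ it tends to zero as $R\to\infty$, by Lemma 8(a). Integrate in $\tau$ and apply dominated convergence. ∎

## 6. Necessity in Theorem 1

**Proposition 13.** *For every ancient solution $z$ there is $\Lambda=\Lambda(z)\in[-\lambda_*,\lambda_*]$ such that the following hold on $\tau\le0$.*

*(a) For each $\lambda>\Lambda$ there is a regular joint $\lambda$-eigenfunction.*

*(b) If $\Lambda>-\lambda_*$, there is a positive joint $\Lambda$-eigenfunction with $k_-=\kappa(\Lambda)$ and $k_+\le\nu(\Lambda)$.*

*Proof.* By Lemma 5 and the local theory, there are $\sigma_n\to-\infty$ and $M,\delta>0$ with $\|z\|_X\le M$ on each $[\sigma_n-\delta,\sigma_n]$. Call $\lambda>-\lambda_*$ *good* if some joint $\lambda$-eigenfunction is regular for all $\tau\le0$.

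For $\lambda$ to be good, it suffices that each $L(\sigma_n)$ have a regular $\lambda$-eigenfunction. Indeed, the $n$-th one extends to a joint eigenfunction that is regular on $[\sigma_n,0]$. All these extensions are recessive at $\tau=0$. So they are proportional, by Lemmas 9(a) and 11(a).

By Lemma 9(b), all large $\lambda$ are good. Define
$$\Lambda=\inf\{\mu\ge-\lambda_*:\text{ every }\lambda>\mu\text{ is good}\}.$$
Then (a) holds. Suppose $\Lambda>-\lambda_*$. Normalize the regular joint eigenfunctions by $|Y(0,0)|=1$, and let $\lambda\downarrow\Lambda$. Along a subsequence we obtain a nonzero, nonnegative joint $\Lambda$-eigenfunction $\phi$. It is recessive by Lemma 9(a). By Lemma 11 it is positive, its exponents do not depend on time, and
$$|Y(x,\sigma_n)|\le C\phi(x,\sigma_n)\qquad\text{for all }x\text{ and }n .$$

Suppose $\phi$ were regular. By Lemma 12, $\mathcal K$ would have the same value at every $\sigma_n$. Lemma 10 would then apply at all these times with a single $\varepsilon$. Every $\lambda$ near $\Lambda$ would be good, contradicting the definition of $\Lambda$.

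Hence $k_+$ is a real root of $P=\Lambda$ other than $\kappa(\Lambda)$. This forces $\Lambda\le\lambda_*$ and $k_+\le\nu(\Lambda)$. ∎

**Proof of necessity in Theorem 1.** Let $z$ exist for all times. Then $z(\tau)$ and $\mathcal Tz(-\tau)$ are both ancient. Let $\lambda_1$ be the value of $\Lambda$ for the first, and $-\mu_1$ its value for the second. We work at time $0$.

For $\lambda>-\lambda_*$, let $\phi_\lambda$ be the recessive $\lambda$-eigenfunction of $L_z$. For $\mu<\lambda_*$, let $\psi_\mu$ be the recessive $(-\mu)$-eigenfunction of $L_{\mathcal Tz}$, so that $L_z^*\psi_\mu=\mu\psi_\mu$. Take both positive near $-\infty$. By Proposition 13, within these ranges,
$$\phi_\lambda>0\ \text{ for }\lambda\ge\lambda_1,\qquad\psi_\mu>0\ \text{ for }\mu\le\mu_1 .$$
Both functions decay exponentially at $-\infty$, together with two derivatives. So by (4),
$$[\phi_\lambda,\psi_\lambda]=0\qquad(|\lambda|<\lambda_*). \tag{11}$$

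We claim that $\lambda_1\le\mu_1$. Otherwise $-\lambda_*\le\mu_1<\lambda_1\le\lambda_*$, and Proposition 13(b) applies to both solutions. The exponents of $\phi_{\lambda_1}$ and $\psi_{\mu_1}$ at $+\infty$ then have sum at most
$$\nu(\lambda_1)+\nu(-\mu_1)=\nu(\lambda_1)-\nu(\mu_1)<0 .$$
Thus $\phi_{\lambda_1}\psi_{\mu_1}$ and $[\phi_{\lambda_1},\psi_{\mu_1}]$ decay exponentially at both ends. Integrating (4) gives
$$(\lambda_1-\mu_1)\int\phi_{\lambda_1}\psi_{\mu_1}=0,$$
which contradicts positivity.

If $[\lambda_1,\mu_1]$ contains a point $\lambda$ with $|\lambda|<\lambda_*$, then (11) and Lemma 6(c) show that $L-\lambda$ is disconjugate.

Otherwise $\lambda_1=\mu_1=\pm\lambda_*$. After applying $\mathcal T$ if necessary, we may take the sign $+$. Then $\phi_{\lambda_*}>0$. As $\mu\uparrow\lambda_*$, a normalized subsequence of the $\psi_\mu$ converges to a nonzero $\psi\ge0$ with $L^*\psi=\lambda_*\psi$. By (11) and Lemma 9(a), $[\phi_{\lambda_*},\psi]=0$. Lemma 6(c) applies again. ∎

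## 7. Proof of Theorem 2

**Lemma 14.** *Let $\phi$ be a positive $\lambda$-eigenfunction of $L_z$, and let $\tilde z=D_\phi z$.*

*(a) $\tilde z\in X$, with norm bounded in terms of bounds for $\|z\|_X$, $|\lambda|$ and $\sup|Y|/\phi$.*

*(b) $L_{\tilde z}^*(1/\phi)=\lambda/\phi$ and $D_{1/\phi}\mathcal T\tilde z=\mathcal Tz$.*

*(c) $E(z)-E(\tilde z)=6\Delta^3-\frac{24}5\Delta^5$, where $\Delta=k_--k_+\in[-1,1]$.*

*(d) If $z(\tau)$ is a solution on $I$ and $\phi$ is a positive joint eigenfunction on $I$, then $D_\phi z$ is a solution on $I$.*

*Proof.* Part (a) follows from Lemma 8(b). Put
$$p=u-\tfrac12+3a'+3a^2,\qquad S=4\lambda-a''-2ap+2a^3 .$$
Equation (7) is equivalent to $q=S-p'$. With $m=p-3a^2$ we therefore have
$$u=\tfrac12+m-3a',\quad q=S-p',\qquad\tilde u=\tfrac12+m+3a',\quad\tilde q=S+p'. \tag{12}$$

(b) The substitution $(a,\lambda,p)\mapsto(-a,-\lambda,p)$ changes the sign of $S$. In (12) it replaces $(z,\tilde z)$ by $(\mathcal T\tilde z,\mathcal Tz)$. This proves (b).

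(c) By (12), the energy density of $\tilde z$ minus that of $z$ is
$$6Sp'+6m'a''-6m^2a'-18a'^3+\tfrac32a'=\Big(24\lambda p-6ap^2+12a^3p-\tfrac{54}5a^5-18aa'^2+\tfrac32a\Big)'.$$
At an end with exponent $k$ we have $p\to3k^2-\frac12$ and $\lambda=P(k)$. There the expression in parentheses tends to $G(k)=\frac{216}5k^5-18k^3+3k$. So $E(z)-E(\tilde z)=G(k_-)-G(k_+)$.

If $\Delta\ne0$, then $P(k_-)=P(k_+)$ gives $3(k_-+k_+)^2+\Delta^2=1$. Substituting this yields the formula.

(d) Equation (9) gives $3a_\tau=p'$. Hence $\tilde u_\tau=q'+2p''=\tilde q'$. Also
$$p_\tau=q'+p''+2ap'=S'+2ap'=a'-a'''-2ua'-6a'^2 .$$
Since $\tilde u-u=6a'$, this says
$$6p_\tau=(\tilde u-\tilde u''-\tilde u^2)-(u-u''-u^2).$$
As $\tilde q=q+2p'$, the second equation of (3) follows. These computations are valid in distributions, because $a,a',p$ are continuous and $p',a''\in L^2_{\rm loc}$.

By (a) and Lemma 11(c), $\tilde z$ is locally bounded in $X$, and so it is weakly continuous. It therefore satisfies Duhamel's formula, which shows that $\tilde z\in C(I;X)$. ∎

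**Sufficiency and boundedness.** Data in $\mathcal G$ give bounded ancient solutions, by Theorem 1. By induction it suffices to prove the following: if $\tilde z_0=D_\phi z_0$ gives a solution $\tilde z$ that exists and is bounded for $\tau\le0$, then so does $z_0$.

The solution $\hat z(\tau)=\mathcal T\tilde z(-\tau)$ is bounded for $\tau\ge0$. By Lemmas 14(b) and 11(c), $1/\phi$ extends to a positive joint eigenfunction $f$ of $L_{\hat z}$ on $\tau\ge0$. Moreover $|(f,f',f'')|\le Cf$ uniformly there. This follows from Lemma 11(c) on $[0,1]$, and from Lemma 11(b) with $\delta=1$ afterwards.

By Lemma 14, $D_f\hat z$ is a bounded solution on $\tau\ge0$ with datum $\mathcal Tz_0$. Reversing time proves the claim.

**Necessity.** Let $z$ be ancient. Suppose first that $\Lambda(z)\ge0$. The eigenfunction of Proposition 13(b) then has $k_-\ge\frac12$ and $k_+\le0$, so $\Delta\in[\frac12,1]$. On this interval $6\Delta^3-\frac{24}5\Delta^5\ge\frac35$. By Lemma 14, one Darboux transform gives an ancient solution whose energy is lower by at least $\frac35$. Call this a *lowering step*. By reflection, a lowering step is also available if $\Lambda(\mathcal Rz)\ge0$.

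Now apply the following procedure to any ancient $z$.

1. If $\Lambda(\mathcal Rz)\ge0$, make a lowering step and start again.
2. Otherwise, Proposition 13(a) for $\mathcal Rz$ at $\lambda=0$ gives, after reflection, a positive joint $0$-eigenfunction $\phi$ of $L_z$ with $k_\pm=-\frac12$. Then $\tilde z=D_\phi z$ is ancient and has the same energy as $z$.
3. If $\Lambda(\tilde z)\ge0$, make a lowering step from $\tilde z$ and start again. Otherwise stop.

Ancient solutions have $E\ge0$, by Lemma 5. So there are at most $\frac53E(z_0)$ lowering steps, and the procedure stops after at most $1+\frac{10}3E(z_0)$ transforms.

When it stops, $\Lambda(\tilde z)<0$, so $L_{\tilde z}$ has a regular $0$-eigenfunction $\tilde\phi$. Also $L_{\tilde z}^*(1/\phi)=0$. Both $\tilde\phi$ and $1/\phi$ are positive and have exponent $\frac12$ at $-\infty$. Hence the constant $[\tilde\phi,1/\phi]$ is zero, and $\tilde z(0)\in\mathcal G$ by Lemma 6. ∎

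The procedure can be run on the initial datum alone. By Proposition 13, $\Lambda(z)$ is the infimum of those $\mu\ge-\lambda_*$ for which $L_{z(0)}$ has a regular eigenfunction at every $\lambda>\mu$. Each eigenfunction used is, up to reflection, the recessive one.

## 8. Proofs of the corollaries

**Corollary 3.** If $v_0=0$, then $L=\partial^3+\alpha\partial+\frac12\alpha'$. Its $0$-eigenfunctions are the quadratic forms in two independent solutions of $h''+\frac\alpha4h=0$, which is the equation $H_{u_0}h=0$.

If $H_{u_0}\ge0$, each nonzero $h$ has at most one zero, by Sturm's theorem. A nonzero real binary quadratic form is either definite or a product of two real linear forms. So every nonzero $0$-eigenfunction has at most two zeros, and Theorem 1 gives a global solution.

If $H_{u_0}\not\ge0$, then $z_0\notin\mathcal G$ by Lemma 7. So one of $T_\pm$ is finite, and $T_-=-T_+$ by time reversal.

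For $A>0$, the lowest eigenvalue of $-\partial^2-\frac A8\operatorname{sech}^2(x/w)$ is $-r^2/w^2$, where $r>0$ and $r(r+1)=Aw^2/8$. Thus $H_{u_0}\ge0$ if and only if $r\le w/4$, that is, $A\le\frac12+\frac2w$. ∎

**Corollary 4.** (b) Let $z_0\notin\mathcal G$. For each $\lambda\in[-\lambda_*,\lambda_*]$, some eigenfunction changes sign three times in a bounded interval. This persists for nearby $\lambda$, so by compactness one bounded interval serves for all these $\lambda$. By Lemma 6, no datum that agrees with $z_0$ there lies in $\mathcal G$.

(a) Suppose $z_n\rightharpoonup z$ weakly in $X$ and $\lambda_n\to\lambda$. Eigenfunctions with convergent $Y(0)$ are bounded in $H^3_{\rm loc}$, and they converge in $C^2_{\rm loc}$ to $\lambda$-eigenfunctions of $L_z$. By Lemma 6(b), $\mathcal G$ is therefore weakly sequentially closed.

Now let $z_n\to z$ be data with $T_+=\infty$, and take the chains of transforms constructed in Section 7. Their lengths are bounded, so along a subsequence they are equal. Each step uses a positive joint eigenfunction on $\tau\le0$ with $|\lambda|\le\lambda_*$.

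Proceed by induction along the chain. The local theory and Lemma 11(b) give $|Y|\le C\phi$ at $\tau=0$, and Lemma 14(a) then bounds the next datum in $X$. Both bounds are uniform in $n$.

Normalize each eigenfunction by $\phi(0)=1$. Along a subsequence, the eigenfunctions converge in $C^2_{\rm loc}$ to positive eigenfunctions, and the data converge weakly. The limit is a chain of Darboux transforms from $z$ into $\mathcal G$. By Theorem 2, $z$ has $T_+=\infty$. So the set of such data is closed. ∎
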